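# The birth-to-death ratio does not decide the multitype contact process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neuhauser conjectured in 1992 that in the multitype contact process on $\mathbb Z^d$, the type with the larger ratio of birth rate to death rate excludes the other. We disprove this in two ways. First, in every dimension there is an open set of rates for which the type with the *smaller* ratio excludes the other. For $d\ge2$ this includes the nearest-neighbour model. Second, the two types coexist for an open set of rates, both in the nearest-neighbour model in high dimension and, for suitable finite neighbourhoods, in every dimension. Both proofs rest on a separation of time scales.

## 1. Introduction

Let $\mathcal N\subset\mathbb Z^d\setminus\{0\}$ be finite and symmetric. Put $n=|\mathcal N|$ and write $x\sim y$ if $y-x\in\mathcal N$. In the multitype contact process $\xi_t\in\{0,1,2\}^{\mathbb Z^d}$, state $0$ means vacant, and for $i=1,2$ site $x$ makes the transitions
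$$i\to0\ \text{ at rate }\delta_i,\qquad 0\to i\ \text{ at rate }\frac{\beta_i}{n}\,\#\{y\sim x:\xi(y)=i\}.$$

Neuhauser [18] conjectured that the type with the larger ratio $\beta_i/\delta_i$, if it can survive alone, drives the other to extinction from translation-invariant initial states containing it. This is Problem 1 in Durrett's Wald lecture [9], where it is posed on $\mathbb Z^2$ for any common dispersal law. It expresses the competitive exclusion principle: one resource supports only one species.

**Previous results.**

- Neuhauser [18] proved the conjecture when $\delta_1=\delta_2$. In that case coexistence requires $\beta_1=\beta_2$ and $d\ge3$. Mountford, Barrios Pantoja and Valesin [17] proved complete convergence for $\delta_1=\delta_2$, $\beta_1\ne\beta_2$.
- By monotonicity, the conjecture holds when one type has both the larger birth rate and the smaller death rate. Stover [19] records this, and gives a sufficient condition for survival of a type with a much larger ratio.
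- Coexistence on an open set of rates was known only after changing the model: on trees [6], on a two-scale graph [13], with forest fires and different dispersal laws [3], and with seasons [4].
- At equal ratios, de Oliveira and Dickman [7] observed numerically an advantage for the slower type in small systems. In a constant environment it disappeared as the system grew.

**New results.** Call an initial law *mixed* if the site states are i.i.d. and each of the two types has positive probability.

**Theorem 1 (the smaller ratio can win).** *Let $d\geq 1$. Suppose $\mathcal N$ contains the unit vectors and, if $d=1$, also $\pm2$. There is a nonempty open set of rates $(\beta_1,\delta_1,\beta_2,\delta_2)$ with $\beta_1/\delta_1<\beta_2/\delta_2$ such that, for every mixed initial law,*
$$\lim_{t\to\infty}\mathbb P(\xi_t(0)=2)=0,\qquad \liminf_{t\to\infty}\mathbb P(\xi_t(0)=1)>0 .$$

Type 2 can survive alone at these rates, since type 1 does so with a smaller ratio.

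**Theorem 2 (competitive exclusion fails).** *There is $d_0$ with the following property. Suppose that either*

*(a) $d\ge d_0$ and $\mathcal N=\{\pm e_1,\dots,\pm e_d\}$, or*

*(b) $d\ge1$ and $\mathcal N=\{\pm M^je_i:1\le i\le d,\ 0\le j<k\}$, where $kd\ge d_0$ and the integer $M$ is large enough in terms of $kd$.*

*Then there is a nonempty open set of rates for which $\liminf_t\mathbb P(\xi_t(0)=i)>0$ for $i=1,2$ and every mixed initial law. For these rates there is a translation-invariant stationary law under which both types almost surely occupy infinitely many sites.*

We do not compute $d_0$, and neither theorem covers nearest neighbours on $\mathbb Z$.

**Method.** The starting idea is Champagnat's [2]. He reduces a birth, death and competition process to a substitution process by separating time scales, taking two limits jointly within a suitable window. The outcome is then read from the invasion fitness of a rare type.

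We make this reduction site by site. When births are fast, vacancies are refilled almost at once, and only the substitutions of one type by the other remain. At equal ratios the substitution process conserves a certain quantity in mean, so the outcome is decided by the rare moments when two adjacent sites are both vacant. If one type is much faster than the other, these moments work against it (Theorem 1). If the speeds are close, they give whichever type is rare a positive invasion fitness (Theorem 2).

We also use block constructions [1], exponential weights [10], corrected test functions [12], one- and two-block estimates [11], and averaging over voter equilibria as in [5]. The convergence theorem of [5] does not apply here, because our perturbation of the voter model is much larger than the reaction it produces.

Throughout, $B(r)=[-r,r]^d\cap\mathbb Z^d$, and $c,C$ are positive constants that may change from line to line.

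## 2. Comparison tools

Construct the process from independent Poisson marks: $i$-death marks at rate $\delta_i$ at each site, and $i$-arrows at rate $\beta_i/n$ on each ordered pair of neighbours. The *frozen process* in a finite set $\Lambda$ uses only the death marks in $\Lambda$ and the arrows pointing into $\Lambda$. We use three facts.

**(M)** Every mark preserves the sitewise order $1\prec0\prec2$ (see [19]). So changing some initial states to type $j$, and freezing $\Lambda^c$ at type $j$, can only enlarge the set of type $j$ and shrink the set of the other type.

**(C)** A frozen process is a finite Markov chain. Its law on a bounded time interval is therefore continuous in the rates, in total variation.

**(D)** Given $p<1$, $k$ and the dimension, every $k$-dependent $\{0,1\}$-valued lattice field with marginals close enough to $1$ dominates an i.i.d. field of density $p$ [15].

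Let the sites of $\mathbb Z^d\times\mathbb Z$ be open independently with probability $p$. The last coordinate is the *level*. A *backward path* is a sequence of open sites with steps $(\pm e_1,-1)$. Independently, let the *seeds* form a stationary, finitely dependent subset of level $0$ with positive density. A site is *wet* if some backward path from it ends at a seed.

**Lemma 3.** *There is $p<1$, independent of the law of the seeds, such that:*

*(a) $\liminf_m\mathbb P((0,m)\text{ is wet})\ge3/4$;*

*(b) the probability that $(0,m)$ is joined to level $0$ by an $\ell^\infty$-connected set of non-wet sites tends to $0$ as $m\to\infty$.*

*Proof.* Let $r(v)$ be the supremum of the number of sites in a backward path from $v$. The contour estimate for oriented percolation [8, §10] gives
$$\mathbb P(r(v)=j)\le q^{j+1}\quad(0\le j<\infty),\qquad q=q(p)\to0\text{ as }p\to1 .$$

Let $v$ have level $m$, and let $E$ be the set of level-$0$ sites reached from $v$. Given a nonempty $E$, we have $r(v)=m+1$ with probability at least $(1-p)^{2|E|}$. So $\mathbb P(0<|E|\le cm)$ is exponentially small in $m$ if $c$ is small. A set of more than $cm$ sites misses the seeds with exponentially small probability. Hence
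$$\mathbb P(r(v)=\infty,\ v\text{ not wet})\le Ce^{-cm}.$$
This proves (a). It also reduces (b) to bounding the probability that a finite connected set $W$ of sites with $r<\infty$ joins $(0,m)$ to distance $\lfloor m/2\rfloor$.

Among the cubes of radius $r(v)$ about $v\in W$, select a disjoint family greedily, in decreasing order of radius. The cubes with doubled radii cover $W$. So there are distinct selected sites $v_1,\dots,v_k$, with radii $r_i$, such that
$$|v_1-(0,m)|\le2r_1,\qquad |v_{i+1}-v_i|\le2r_i+2r_{i+1}+1,\qquad \sum_i(4r_i+1)\ge\lfloor m/2\rfloor .$$
The events $\{r(v_i)=r_i\}$ depend on disjoint cubes. Counting positions, the probability is at most
$$\sum_k\sum_{r_1,\dots,r_k}\prod_iC(r_i+1)^{2d+2}q^{r_i+1},$$
where the sum is restricted by the last inequality. For small $q$ this is the tail of a convergent series. ∎

## 3. Proof of Theorem 1

Take
$$\delta_1=1,\qquad \beta_1=nR,\qquad \delta_2=R,\qquad \beta_2=nR^2. \tag{1}$$
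The ratios are equal. A vacancy is filled at rate $R$ by each neighbour of type 1, and at rate $R^2$ by each neighbour of type 2. Let $\Lambda$ be a box, and freeze $\Lambda^c$ at type 2.

### 3.1 The substitution chain

For $A\subset\mathbb Z^d$, let $k_x$ be the number of neighbours of $x$ in $A$. Call $A\supset\Lambda^c$ *regular* if $k_x\ge1$ for all $x\in A$. Identify a regular $A$ with the configuration that has type 2 on $A$ and type 1 elsewhere. A *domino* is a two-site component of $A$.

Let $A_t$ be the Markov chain on regular sets with these moves:

1. A site $x\notin A$ with $k_x\ge1$ is added at rate $1$.
2. A site $x\in A\cap\Lambda$ is deleted at rate $(n-k_x)/k_x$. Any sites that become isolated are deleted with it.
3. Each domino is deleted at additional rate $2$.

**Lemma 4.** *Fix $\Lambda$, $T$ and $A_0$. The frozen process and the chain, both started from $A_0$, can be coupled so that the following holds with probability tending to $1$ as $R\to\infty$. Type 2 stays in $\bigcup_{t\le T}A_t$ during $[0,T]$, and every site outside $A_T$ has type 1 at time $T$.*

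*Proof.* Constants here may depend on $\Lambda$. A *flicker* is the death of a type 2 individual that has a type 2 neighbour, followed, as the very next event, by a type 2 birth at the same site. Flickers occur at rate $O(R)$, have mean duration $O(R^{-2})$, and change nothing. Such a death fails to be a flicker with probability $O(1/R)$, so failures occur at bounded rate.

Suppose a configuration differs from a regular $A'$ only at sites outside $A'$ that have no type 2 neighbour. Each of these sites moves along $2\to0\to1$ at rates of order $R$, as long as the vacant ones have type 1 neighbours. This will be so in every case below. The clean-up takes mean time $O(1/R)$. With probability $1-O(1/R)$ only flickers intervene, and the process reaches $A'$.

Apart from flickers and events of rate $O(1/R)$, a regular configuration is left in three ways.

*A type 1 site $x$ dies, at rate $1$.* With probability $1-O(1/R)$, it is refilled by type 2 if $k_x\ge1$, and by type 1 otherwise. This gives move 1.

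*A type 2 site $x$ dies and is next refilled by type 1.* The rate is $R\cdot R(n-k_x)/(R^2k_x+O(R))$. After clean-up this gives move 2.

*A type 2 site $x$ dies, and next a given type 2 site $y$ dies.* The rate tends to $1/k_x$. If $\{x,y\}$ is not a domino, type 2 refills both sites with probability $1-O(1/R)$. If it is a domino, the clean-up gives both sites to type 1. The two possible orders of death give move 3.

Remove the flickers and these transitions, of total duration $o(1)$, from the time axis. What remains is a chain whose rates converge to those of $A_t$, up to events of rate $O(1/R)$. With probability tending to $1$, none of the three kinds of transition occurs within $o(1)$ of time $T$. The lemma follows. ∎

### 3.2 Type 2 retreats

**Lemma 5.** *Let $\Lambda=B(7d^2L)$ and $A_0=B(3dL)^c$. There are integers $T=T(L)$ such that, as $L\to\infty$,*
$$\mathbb P\big(A_t\cap B(L)=\emptyset\text{ for all }t\le T,\ \ A_T\cap B(5dL)=\emptyset\big)\to1 .$$

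*Proof.* Let $w(x)=e^{-\lambda|x|_1}$ with $0<\lambda\le1$, and put
$$Z=\sum_{x\in A}k_xw(x)=\sum_{\text{edges }\{x,y\}\subset A}\big(w(x)+w(y)\big).$$
A *boundary site* is an endpoint of an edge between $A$ and $A^c$. Let $I$ be the total weight of boundary sites, and $Y$ the total weight of sites in dominoes. Fix $\rho$ large in terms of $\mathcal N$, and let $b$ be the total weight of sites within distance $\rho$ of $\Lambda^c$. Let $\mathcal G$ be the generator of the chain. Until $\lambda$ is fixed, constants depend only on $\mathcal N$.

Consider an edge with $x\in A$ and $y\notin A$. Through move 1 it contributes $w(x)+w(y)$ to $\mathcal GZ$. Move 2 at $x\in\Lambda$ changes $Z$ by $-2k_xw(x)(1+O(\lambda))$, since deleting isolated sites removes no edge. So it contributes $-2w(x)(1+O(\lambda))$ for each of the $n-k_x$ such edges at $x$. The leading terms cancel, and
$$\mathcal GZ\le C\lambda I-2Y+Cb. \tag{2}$$
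All moves have bounded rate and range and occur at boundary sites. Hence also $\mathcal GI\le CI$ and $\mathcal GZ\le CZ$.

Next we show that boundary sites produce dominoes. Take a boundary site at distance more than $\rho$ from $\Lambda^c$. It is equal or adjacent to some $y\notin A$ with $k_y\ge1$. Put $U=y+B(\rho/2)$ and $u=y+e_1$. Put $v=y+2e_1$ if $d\ge2$, and $v=y+3$ if $d=1$. Then $u\sim v$, and both $U\setminus\{y\}$ and $U\setminus\{u,v\}$ are connected.

By move 1, we can add all of $U\setminus\{y\}$ to $A$. By move 2, spreading from $y$, we can then delete all of $U\setminus\{u,v\}$. This leaves the domino $\{u,v\}$. Each move used has rate at least $1/n$, so with probability at least $c$ the domino is present throughout $[1/2,1]$. Summing over boundary sites gives
$$\int_0^1\mathbb EY_t\,dt\ge c(I_0-b).$$
Since $\mathbb EI_t\le e^{Ct}I_0$, we can now fix $\lambda$ so small that (2) yields $\mathbb EZ_1\le Z_0-cI_0+Cb$, from any initial state.

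If $Z<1$, then $0\notin A$. A monotone lattice path from any $x\in A$ to $0$ then contains a boundary site $y$, and $w(x)=w(y)w(x-y)$. Hence $Z\le nI\sum_zw(z)=CI$. Let $\sigma$ be the first integer time at which $Z\ge1$. By the Markov property,
$$\mathbb E[Z_m;\sigma\ge m]\le(1-c)^mZ_0+Cb. \tag{3}$$
Apply the maximal inequality to the supermartingale $e^{-Ct}Z_t$ on each unit interval. With (3), this gives
$$\mathbb P\Big(\sup_{t\le T}Z_t\ge a\Big)\le C(Z_0+Tb)/a\qquad(0<a\le1). \tag{4}$$

Now $Z_0\le CL^de^{-3\lambda dL}$ and $b\le CL^de^{-7\lambda d^2L}$. Choose $T=O(L)$ with $(1-c)^T\le e^{-7\lambda d^2L}$. If $A$ meets $B(L)$, then $Z\ge e^{-\lambda dL}$. If $A$ meets $B(5dL)$, then $Z\ge e^{-5\lambda d^2L}$. So (4) and (3) prove the lemma. ∎

### 3.3 Conclusion

Consider the frozen process with $\Lambda$ and $A_0$ as in Lemma 5. Let $E$ be the event that $B(L)$ contains no type 2 during $[0,T]$, and that $B(5dL)$ is entirely of type 1 at time $T$. Taking $L$ large and then $R$ large, we can make $\mathbb P(E)$ as close to $1$ as we wish. By (C), this persists in a neighbourhood of the rates (1). That neighbourhood contains a nonempty open set on which $\beta_1/\delta_1<\beta_2/\delta_2$.

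Call $(z,m)$ open if $E$ occurs for the marks shifted by $(2Lz,mT)$. The range of dependence is bounded in terms of $d$, so (D) allows us to apply Lemma 3. Call $(z,0)$ a seed if $2Lz+B(3dL)$ is initially of type 1.

By (M) and induction along backward paths, a wet site $(z,m)$ has two properties:

- $2Lz+B(3dL)$ is of type 1 at time $mT$;
- the cell $(2Lz+B(L))\times[mT,(m+1)T]$ contains no type 2.

The ancestral line of a type 2 individual at $(0,t)$ therefore traces a connected set of non-wet sites down to level $0$. Lemma 3(b) gives $\mathbb P(\xi_t(0)=2)\to0$. Lemma 3(a) gives $\liminf_t\mathbb P(\xi_t(0)=1)\ge\frac34e^{-\delta_1T}$. ∎

## 4. Nearly equal speeds: eliminating the vacancies

Until the last paragraph of Section 7, we use nearest neighbours in dimension $d\ge3$, so $n=2d$. Take
$$\delta_1=1,\qquad\delta_2=1+\varepsilon,\qquad\beta_i=R\delta_i,\qquad 0\le\varepsilon\le1 .$$
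Put $S=\delta_1+\delta_2$ and $P=\delta_1\delta_2$. Let $a_x=\mathbf 1\{\xi(x)=2\}$, and let $\bar a_x$ be the average of $a$ over the neighbours of $x$. Let $s_x=\delta_{\xi(x)}$, with $s_x=0$ at a vacancy.

The generator is $\mathcal L=R\mathcal B+\mathcal D$. Under $\mathcal B$, site $y$ gives birth onto each vacant neighbour at rate $s_y/n$. Under $\mathcal D$, site $x$ is vacated at rate $s_x$.

### 4.1 The expansion

Let $\Omega_k$ be the set of configurations whose vacant components all have at most $k$ sites. Call an $\varepsilon$-dependent function on $\bigcup_k\Omega_k$ *tame* if, on each $\Omega_k$, it depends on a fixed finite set of sites and is smooth in $\varepsilon\in[0,1]$.

Under $\mathcal B$ alone, the vacant components fill up independently. Define
$$\Pi G=\lim_{t\to\infty}e^{t\mathcal B}G,\qquad \Gamma G=\int_0^\infty(e^{t\mathcal B}G-\Pi G)\,dt .$$
Then $\Pi G$ is an average of values of $G$ on $\Omega_0$, and
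$$\mathcal B\Pi G=0,\qquad\mathcal B\Gamma G=\Pi G-G,\qquad \Gamma G=0\text{ on }\Omega_0 .$$

The operators $\Pi$ and $\Gamma$ preserve tameness, since on $\Omega_k$ they involve only a finite absorbing chain. So does $\mathcal D$, since one death takes $\Omega_k$ into $\Omega_{nk+1}$.

For a local function $F$ on $\Omega_0$, let $\mathcal A_jF$ be the restriction of $\mathcal D(\Gamma\mathcal D)^j\Pi F$ to $\Omega_0$. Telescoping gives
$$\mathcal L\sum_{j=0}^3R^{-j}(\Gamma\mathcal D)^j\Pi F=\sum_{j=0}^2R^{-j}\,\Pi\mathcal A_jF+R^{-3}\mathcal D(\Gamma\mathcal D)^3\Pi F. \tag{5}$$
The operator $\mathcal A_0$ generates the substitution process, in which each vacancy is refilled immediately. It changes one site at a time, and
$$\mathcal A_0a_x=P\,\frac{\bar a_x-a_x}{1+\varepsilon\bar a_x}. \tag{6}$$
At $\varepsilon=0$ it is the generator of the voter model.

**Lemma 6.** *At $\varepsilon=0$, each $\mathcal A_ja_0$ has the form $\sum_zc_za_z$, with $\sum_zc_z=0$ and $c_z=c_{-z}$.*

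*Proof.* Consider functions $\sum_{z\notin V}c_z(V)a_z$, where $V$ is the vacant set and the total $\sum_{z\notin V} c_z(V)$ does not depend on $V$. At $\varepsilon=0$ the vacant set evolves without regard to types, and each newborn copies its parent. So $\Pi$, $\Gamma$ and $\mathcal D$ preserve this class. The first preserves the total, and the other two make it zero. Reflection symmetry gives $c_z=c_{-z}$. ∎

### 4.2 Two exact identities

Write $G_x$ for the translate of a local function $G$ by $x$. For functions on $\Omega_0$, write $G\equiv G'$ if $\sum_xG_x=\sum_xG'_x$ identically on every large torus.

Put $\kappa=n/(n-1)$. For $x\sim y$, define
$$\alpha_{xy}=\frac1{n-1}\sum_{z\sim x,\,z\ne y}a_z,\qquad \mu_{xy}=\frac{\alpha_{xy}+\alpha_{yx}}2,\qquad \ell_{xy}=\alpha_{xy}+\kappa a_y-(1+\kappa)\mu_{xy}.$$
Let $\bar\ell_x=n^{-1}\sum_{y\sim x}\ell_{xy}$. This linear form is symmetric about $x$ and does not involve $a_x$. Set
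$$h=a_0+\tfrac\varepsilon2a_0\bar a_0,\qquad g=S\big(\kappa a_0+\tfrac\varepsilon2a_0\bar\ell_0\big),\qquad \Psi^\varepsilon=-S\,(\mathcal A_0a_0)\,\frac1n\sum_{y\sim0}\frac{\ell_{0y}\,\mu_{0y}}{1+\varepsilon\mu_{0y}} .$$

**Lemma 7.** *We have $\mathcal A_0h\equiv0$ and $\mathcal A_1h-\mathcal A_0g\equiv\varepsilon^2\Psi^\varepsilon$.*

*Proof.* By continuity we may assume $\varepsilon>0$. Work on a large torus, and let
$$H=\frac1n\sum_{\text{edges }\{x,y\}}s_xs_y .$$
On $\Omega_0$ we have $H=\text{const}+\varepsilon\sum_xh_x$. Fix $\eta\in\Omega_0$, and put $m_x=n^{-1}\sum_{z\sim x}s_z$, evaluated in $\eta$. Let $\eta^x$ and $\eta^{xy}$ denote $\eta$ with the indicated sites vacated.

Both types satisfy $s=S-P/s$. Suppose a vacancy has $j$ occupied neighbours, whose values of $s$ sum to $w$. The parent is chosen with probability proportional to $s$, so the newborn has mean value $S-Pj/w$. Hence
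$$s_x\big[\Pi H(\eta^x)-H(\eta)\big]=s_xm_x(S-P/m_x-s_x)=P(m_x-s_x). \tag{7}$$
Summing over $x$ gives $\mathcal A_0H=0$, which is the first identity.

For the second, we compute
$$\mathcal D\Pi H(\eta^x)=\sum_{y\ne x}s_y\big[\Pi H(\eta^{xy})-\Pi H(\eta^x)\big].$$
If $y\not\sim x$, the term equals $P(m_y-s_y)$, as in (7). If $y\sim x$, put
$$w_x=nm_x-s_y,\qquad w_y=nm_y-s_x,\qquad M_{xy}=\frac{w_x+w_y}{2(n-1)}=1+\varepsilon\mu_{xy}.$$
The part of $nH$ involving $x$ or $y$ is $s_xw_x+s_yw_y+s_xs_y$. Its mean after filling $\eta^x$ is
$$Sw_x+(S+w_y)s_y-Pn. \tag{8}$$
In $\eta^{xy}$, site $y$ is filled first with probability $w_y/(w_x+w_y)$, and it then has mean value $S-P(n-1)/w_y$. Insert this in (8) and add the symmetric case. The mean after filling $\eta^{xy}$ is
$$S(w_x+w_y)+S^2-P(n-1)-SP/M_{xy}-Pn .$$
Subtract (8), multiply by $s_y/n$, and use $s_y(S-s_y)=P$. The term for $y\sim x$ becomes
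$$P(m_y-s_y)+\frac Pn(s_y-s_x)+\frac{SP}n\Big(1-\frac{s_y}{M_{xy}}\Big).$$
After summing over all $y\neq x$, the parts without the factor $S$ add up to $P\sum_z(m_z-s_z)=0$.

A single vacancy at $x$ has mean lifetime $1/m_x$ under $\mathcal B$, and $\Pi\mathcal D\Pi H=\Pi\mathcal A_0H=0$. Therefore, summing over ordered pairs,
$$\mathcal A_1H=\frac{SP}n\sum_{x\sim y}\frac{s_x}{m_x}\Big(1-\frac{s_y}{M_{xy}}\Big). \tag{9}$$

Put $r_x=1-s_x/m_x$, so that $Pr_x=\varepsilon\mathcal A_0a_x$ by (6). We have
$$M_{xy}-\tfrac12(s_x+s_y)=\tfrac\kappa2(r_xm_x+r_ym_y).$$
Symmetrizing in $x$ and $y$ gives $\sum_{x\sim y}(1-s_y/M_{xy})=\sum_{x\sim y}\kappa r_xm_x/M_{xy}$. So the sum in (9) equals
$$\sum_{x\sim y}r_x\Big(\frac{\kappa m_x+s_y}{M_{xy}}-1\Big)=\sum_{x\sim y}r_x\Big(\kappa+\varepsilon\ell_{xy}-\varepsilon^2\frac{\ell_{xy}\mu_{xy}}{1+\varepsilon\mu_{xy}}\Big).$$
Here we used $\kappa m_x+s_y=1+\varepsilon\alpha_{xy}+\kappa(1+\varepsilon a_y)$.

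Finally, the two stated properties of $\bar\ell$ give $\mathcal A_0\sum_x\frac12a_x\bar\ell_x=\sum_x\bar\ell_x\,\mathcal A_0a_x$. Dividing (9) by $\varepsilon$ proves the second identity. ∎

### 4.3 The joint limit

Let $L$ be a large integer. From now on,
$$\varepsilon=L^{-4/7},\qquad R=\varepsilon^{-3/2},\qquad\text{so that}\quad \varepsilon^2/R=L^{-2},\quad \varepsilon^2L\to0,\quad\varepsilon^4L^2\to0. \tag{10}$$

For finitely supported $\varphi$, put $\langle\varphi,G\rangle=\sum_x\varphi(x)G_x$ and $\Delta\varphi(x)=n^{-1}\sum_{y\sim x}(\varphi(y)-\varphi(x))$. Let $\nabla\varphi$ and $\nabla^2\varphi$ denote the arrays of first and second differences. Write $\Psi=\Psi^0$, and define the corrected density
$$\Phi=\sum_{j=0}^3R^{-j}(\Gamma\mathcal D)^j\Pi(h-g/R).$$

**Proposition 8.** *On $\Omega_k$ we have $|\Phi-\Pi a_0|\le C_k\varepsilon$ and*
$$\big|\mathcal L\langle\varphi,\Phi\rangle-\langle\Delta\varphi,\Phi\rangle-L^{-2}\langle\varphi,\Pi\Psi\rangle\big|\le C_k\big(\varepsilon\|\nabla^2\varphi\|_1+\varepsilon^2\|\nabla\varphi\|_1+\varepsilon^4\|\varphi\|_1\big). \tag{11}$$

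*Proof.* The first claim follows from tameness.

Suppose $G\equiv0$ depends on a fixed finite set of sites. Expand it in multilinear monomials in the $a_z$. The coefficients sum to zero over each translation class of monomials, so
$$|\langle\varphi,G\rangle|\le C\|G\|_\infty\|\nabla\varphi\|_1 .$$
Suppose also that $G$ has degree at most two and is invariant under $x\mapsto-x$. A set of one or two points is a translate of its reflection. So the coefficients in each class have zero first moment as well, and the bound improves to $C\|G\|_\infty\|\nabla^2\varphi\|_1$. Both bounds pass to $\Pi G$, because $\Pi$ is an average.

By (5),
$$\mathcal L\Phi=\Pi\big[\mathcal A_0h+R^{-1}(\mathcal A_1h-\mathcal A_0g)+R^{-2}(\mathcal A_2h-\mathcal A_1g)\big]+O(R^{-3}).$$
All three terms are reflection invariant. We treat them in turn.

*First term.* Expand $\mathcal A_0h=(\bar a_0-a_0)+\varepsilon G_1+\varepsilon^2G_2^\varepsilon$. Lemma 7 gives $G_1\equiv G_2^\varepsilon\equiv0$. The function $G_1$ has degree at most two, by (6) and because the voter generator does not raise degree. So this term contributes
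$$\langle\Delta\varphi,\Pi a_0\rangle+O\big(\varepsilon\|\nabla^2\varphi\|_1+\varepsilon^2\|\nabla\varphi\|_1\big).$$

*Second term.* By Lemma 7, $\mathcal A_1h-\mathcal A_0g-\varepsilon^2\Psi^\varepsilon\equiv0$. At $\varepsilon=0$ this function has the form given in Lemma 6. So this term contributes
$$L^{-2}\langle\varphi,\Pi\Psi^\varepsilon\rangle+R^{-1}O\big(\|\nabla^2\varphi\|_1+\varepsilon\|\nabla\varphi\|_1\big).$$

*Third term.* By Lemma 6, it contributes $R^{-2}O(\|\nabla^2\varphi\|_1+\varepsilon\|\varphi\|_1)$.

Replace $\Pi a_0$ by $\Phi$ and $\Psi^\varepsilon$ by $\Psi$, each a change of $O(\varepsilon)$. Then (10) gives (11). ∎

## 5. The invasion fitness is positive

We use the Holley–Liggett theorem [14, Ch. V]. For $d\ge3$, every stationary law of the voter model is a mixture of laws $\nu_u$, $0\le u\le1$. Each $\nu_u$ is translation invariant and spatially mixing. Moreover $\int\prod_{x\in A}a_x\,d\nu_u=\mathbb E\,u^{N_A}$, where $N_A$ is the final number of coalescing simple random walks started from $A$.

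**Lemma 9.** *We have $f(u):=\int\Psi\,d\nu_u=\gamma_d\,u(1-u)(1-2u)$, where*
$$\gamma_d=\frac1{3n^2}+O(n^{-3})\qquad(n=2d\to\infty).$$

*Proof.* Let $c_2(x-y)$ be the probability that walks from $x$ and $y$ coalesce. Let $c_3(x,y,z)$ be the probability that all three walks coalesce. If $\Sigma$ is the sum of $c_2$ over the three pairs, then
$$\int a_xa_ya_z\,d\nu_u=uc_3+u^2(\Sigma-3c_3)+u^3(1-\Sigma+2c_3).$$
The function $c_2$ is harmonic away from $0$. So for $z,z'\ne0$,
$$\int(\bar a_0-a_0)a_za_{z'}\,d\nu_u=u(1-u)(1-2u)\,\Theta(z,z'),$$
where
$$\Theta(z,z')=\frac1n\sum_{x\sim0}c_3(x,z,z')-c_3(0,z,z').$$
In particular $\Theta(z,z)=0$. Since
$$\Psi=-2(\bar a_0-a_0)\,\frac1n\sum_{y\sim0}\ell_{0y}\mu_{0y},$$
the function $f$ has the stated form. It remains to estimate $\gamma_d$.

*Two walks.* Let $p^{(j)}$ be the $j$-step kernel of simple random walk. The classical expansion $\sum_jp^{(j)}(0)=1+1/n+O(n^{-2})$ [16] gives $c_2(e_1)=1/n+O(n^{-2})$. For $|z|_1\ge2$ it gives
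$$c_2(z)\le p^{(2)}(z)+p^{(3)}(z)+2\sum_{j\ge2}p^{(2j)}(0)=O(n^{-2}).$$
Hence two walkers at such a displacement ever become adjacent with probability at most $c_2(z)/c_2(e_1)=O(1/n)$.

*Three walks.* For three distinct sites, $c_3=O(n^{-2})$. If the sites do not form a connected set, then $c_3=O(n^{-3})$. Indeed, either the triple becomes connected before any coalescence, or the first coalescence leaves two non-adjacent walkers. Each alternative has probability $O(1/n)$, and full coalescence then costs a further $O(n^{-2})$.

If the three sites form a path, condition on the first jump, which has $3n$ equally likely values. Two of these jumps put an end on the middle site, leaving an adjacent pair. Two put the middle on an end, leaving a non-adjacent pair. Only $O(1)$ others keep the triple connected, because distinct sites have at most two common neighbours. Therefore $c_3=\frac2{3n^2}+O(n^{-3})$ for a path.

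The same count of common neighbours now gives, uniformly in $z,z'\neq 0$,
$$\Theta(z,z')=O(n^{-3})+\begin{cases}-\dfrac2{3n^2}&\text{if $0,z,z'$ form a three-site path with $0$ in the middle,}\\[2mm] \ \ \dfrac1{3n^2}&\text{if they form a three-site path with $0$ at an end,}\\[1mm] \ \ 0&\text{otherwise.}\end{cases}$$

Write $\alpha=\alpha_{0y}$ and $\alpha'=\alpha_{y0}$. Then
$$\ell_{0y}\mu_{0y}=\frac\kappa2a_y\alpha+\frac\kappa2a_y\alpha'-\frac\kappa2\alpha\alpha'+\frac{1-\kappa}4\alpha^2-\frac{1+\kappa}4\alpha'^2 .$$
The first term consists of paths with $0$ in the middle, and the second of paths with $0$ at an end. In the third, only a fraction $O(1/n)$ of the monomials give paths. The fourth has coefficient $O(1/n)$. The fifth gives no paths. Hence
$$\gamma_d=-2\Big(-\frac1{3n^2}+\frac1{6n^2}\Big)+O(n^{-3}).\qquad∎$$

Fix $d_0\ge3$ such that $\gamma_d>0$ for all $d\ge d_0$.

## 6. The reaction–diffusion limit

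Fix an integer $K$ and $T>0$. Consider the frozen process in $\Lambda=B(KL)$ with the rates given by (10). Start it from any configuration without vacancies, which may depend on $L$.

**Lemma 10.** *Let $k=3(d+3)$, and let $\tau$ be the exit time from $\Omega_k$. As $L\to\infty$,*
$$\mathbb P(\tau\le TL^2)\to0,\qquad \sup_{x,\ t\le TL^2}\mathbb P(\xi_t(x)=0)\to0 .$$

*Proof.* Cut time into slots of length $R^{-1/2}=L^{-3/7}$, and put $J=(k+1)^2$. There are $O(L^{d+3})$ relevant pairs of a site and a slot. By a union bound, both of the following hold with probability tending to $1$:

- in every slot, every ordered edge pointing into $\Lambda$ carries arrows of both types;
- every cube of radius $k+1$ has at most $k$ death marks in any $2J$ consecutive slots.

We claim that on this event, a site that is vacant at the end of slot $j$ has a death mark in the last $J$ slots. This is clear for $j\le J$, and we proceed by induction.

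Let $x$ have no death mark in the last $J$ slots. One of the sites $x+e_1,\dots,x+(k+1)e_1$, say $y$, has no death mark in the last $2J$ slots. By induction, $y$ is occupied throughout the last $J$ slots. These slots contain a run of $k+1$ consecutive slots with no death mark in the cube of radius $k+1$ about $x$. During that run, occupation spreads from $y$ to $x$, at least one step per slot. After that $x$ stays occupied. This proves the claim.

So at any time, every vacant site has a death mark in the last $J+1$ slots. This rules out connected vacant sets of $k+1$ sites. It also gives $\mathbb P(\xi_t(x)=0)\le CR^{-1/2}+o(1)$. ∎

Let $Q=(-K,K)^d$. Let $\mathcal U$ be the set of measurable functions $Q\to[0,1]$ with the weak-$*$ topology, which is compact and metrizable. Define
$$u^L(t,y)=\Pi a_{\lfloor Ly\rfloor}(\xi_{tL^2\wedge\tau}).$$

**Proposition 11.** *The processes $u^L$ are tight in $D([0,T];\mathcal U)$. Every limit $u$ has continuous paths and almost surely solves*
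$$\partial_tu=\frac1n\sum_{j=1}^d\partial_j^2u+f(u) \tag{12}$$
*in the sense of distributions in $(0,T)\times Q$.*

*Proof.* We apply Dynkin's formula to $\langle\varphi_t,\Phi\rangle$, stopped at $\tau$. The test functions are supported at distance of order $L$ from $\Lambda^c$, so (11) applies to the frozen process.

A jump at $x$ changes $\langle\varphi_t,\Phi\rangle$ by at most $C\sum_{|y-x|\le C}|\varphi_t(y)|$. Births and deaths alternate at each site, so the mean number of jumps at a site in a unit time interval is bounded. The martingale increment over a unit interval $J$ therefore has variance at most
$$C\sum_x\sup_{t\in J}\varphi_t(x)^2. \tag{13}$$

*Step 1: tightness.* Take $\varphi=L^{-d}\chi(\cdot/L)$ with $\chi\in C_c^\infty(Q)$. Over time $TL^2$, the error in (11) integrates to $O(\varepsilon+\varepsilon^2L+\varepsilon^4L^2)=o(1)$. The martingale has variance $O(L^{2-d})$. So, uniformly in $t\le T$ and in probability,
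$$\int\chi\,\big(u^L(t)-u^L(0)\big)=\int_0^t\!\!\int\Big(\frac{u^L}n\sum_j\partial_j^2\chi+\chi\,\Pi\Psi_{\lfloor Ly\rfloor}(\xi_{sL^2\wedge\tau})\Big)dy\,ds+o(1). \tag{14}$$
The integrand is bounded. This gives tightness and continuity of the limits.

Pass to a subsequence, and couple the processes so that $u^L\to u$ almost surely. It remains to identify the last term of (14).

Fix $K'<K$. Write $\|\cdot\|$ for the norm in $L^1(\mathbb P\otimes dt\otimes dy)$, with $(t,y)\in[0,T]\times[-K',K']^d$. Let $p_t$ be the kernel of $e^{t\Delta}$. For a local function $G$ of the variables $a_z$, and $r\geq 1$, put
$$G^{(r)}(t,y)=\sum_zp_r(z-\lfloor Ly\rfloor)\,G_z(\xi_{tL^2}).$$

*Step 2: local equilibrium.* Average the law of $\xi_{tL^2}$, seen from $\lfloor Ly\rfloor$, over $(t,y)$. By Lemma 10, every limit of these laws is carried by $\Omega_0$.

For local $F$ we have $\mathcal L\Pi F=\mathcal D\Pi F$. This is bounded on $\Omega_k$. Away from vacancies it equals the voter generator applied to $F$, up to $O(\varepsilon)$. Dynkin's formula over time $TL^2$ shows that its average tends to zero.

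So every limit law is stationary for the voter model, and is a mixture of the $\nu_v$. Under $\nu_v$, the $p_r$-averages of $a_0$ and $\Psi$ converge in $L^2$ to $v$ and $f(v)$ as $r\to\infty$. Therefore
$$\lim_{r\to\infty}\limsup_{L\to\infty}\big\|\Psi^{(r)}-f(a_0^{(r)})\big\|=0. \tag{15}$$

*Step 3: from local to macroscopic density.* Choose $\chi\in C_c^\infty(Q)$ equal to $1$ near $[-K',K']^d$. Fix $0<\eta<1\wedge T$, $t\in[\eta,T]$ and $x=\lfloor Ly\rfloor$. For $s\in[(t-\eta)L^2,tL^2]$, use the test function
$$\varphi_s(z)=\chi(z/L)\,p_\varrho(z-x),\qquad\varrho=r+tL^2-s .$$
We have the standard bounds $\|\nabla^jp_\varrho\|_1\le C\varrho^{-j/2}$ for $j=1,2$, and $\|p_\varrho\|_2^2\le C\varrho^{-d/2}$. Since $\varrho\le2L^2$ for large $L$, they give
$$\|\nabla^j\varphi_s\|_1\le C\varrho^{-j/2}\quad(j=0,1,2),\qquad\|(\partial_s+\Delta)\varphi_s\|_1\le CL^{-1}\varrho^{-1/2}.$$

The terms in Dynkin's formula are then bounded as follows.

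- The term with $(\partial_s+\Delta)\varphi_s$ and the reaction term together integrate to $O(\sqrt\eta)$.
- The error in (11) integrates to $O(\varepsilon\log L+\varepsilon^2L+\varepsilon^4L^2)=o(1)$.
- The martingale has variance $O(r^{1-d/2})$. This follows from (13) and the inequality $p_{\varrho}\le e\,p_{\varrho'}$ for $0\le\varrho'-\varrho\le1$.

At the final time, $\langle\varphi_s,\Phi\rangle=a_0^{(r)}(t,y)+o(1)$ in probability, by Lemma 10. At the initial time, the local central limit theorem shows that it converges to $W_\eta(\chi u(t-\eta))(y)$. Here $W_\eta$ is the semigroup generated by $n^{-1}\sum_j\partial_j^2$.

As $\eta\to0$, this last function converges to $u$ in $\|\cdot\|$, by continuity of translations in $L^1$. Hence
$$\limsup_{L\to\infty}\|a_0^{(r)}-u\|\le Cr^{(2-d)/4}. \tag{16}$$

By Lemma 10 and smoothness of the test function, $\Pi\Psi$ in (14) can be replaced by $\Psi^{(r)}$, with error $o(1)$ for fixed $r$. By (15) and (16), letting $L\to\infty$ and then $r\to\infty$ replaces it by $f(u)$. ∎

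## 7. Proof of Theorem 2

Let $d\ge d_0$ and $\gamma=\gamma_d>0$.

**Invasion in the limit equation.** Choose an integer $K\ge4$ with $\pi^2/(8(K-1)^2)\le\gamma/4$. On $Q'=(-K+1,K-1)^d$, put
$$\psi(y)=\prod_{j=1}^d\cos\frac{\pi y_j}{2(K-1)},\qquad\text{so that}\quad\frac1n\sum_j\partial_j^2\psi\ge-\frac\gamma4\psi .$$

Let $u$ be a weakly continuous $[0,1]$-valued solution of (12) in $Q$, with $\int_{[0,1)^d}u(0)\ge\zeta$. By interior parabolic regularity, it is a classical solution for $t>0$.

Since $f(u)\ge-\gamma u$, we can compare $u$ with the Dirichlet heat equation in $Q'$. Start the comparison at a positive time, and let that time tend to $0$. The Dirichlet kernel at time $1$ is at least $c\psi(y)$ for starting points in $[0,1]^d$. So $u(1)\ge c_0\zeta\psi$, with $c_0>0$ independent of $\zeta$.

Fix $\zeta\in(0,1)$ so small that $c_0\zeta<1/8$ and $\frac18\int_{\pm e_1+[0,1)^d}\psi\ge2\zeta$ for both signs. Define $T$ by $c_0\zeta e^{\gamma(T-1)/4}=1/8$.

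On $[0,1/8]$ we have $f(v)\ge\gamma v/2$. So $c_0\zeta e^{\gamma(t-1)/4}\psi$ is a subsolution on $[1,T]\times Q'$, and $u(T)\ge\psi/8$. Thus
$$\int_{[0,1)^d}u(0)\ge\zeta\quad\Longrightarrow\quad\int_{\pm e_1+[0,1)^d}u(T)\ge2\zeta\ \text{ for both signs}. \tag{17}$$
Because $f(1-v)=-f(v)$, the same implication holds for $1-u$.

**The block estimate.** Let $C_j=jLe_1+\{0,\dots,L-1\}^d$. Call $C_j$ *$i$-good* if it contains at least $\zeta L^d$ individuals of type $i$. Consider the frozen process in $B(KL)$, with the other type outside, started without vacancies and with $C_0$ $i$-good. We claim that
$$\mathbb P\big(C_{-1}\text{ and }C_1\text{ are $i$-good at time }TL^2\big)\to1, \tag{18}$$
uniformly over these initial states and over $i=1,2$.

Otherwise, take a sequence of initial states violating (18), and apply Proposition 11. By Lemma 10, the integrals of $u^L(T)$ and $1-u^L(T)$ over a unit cube differ from the corresponding densities of types 2 and 1 by $o(1)$ in probability. This contradicts (17).

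Fix $L$ so large that the probability in (18) exceeds the threshold required by (D) for range $2K+1$ and the $p$ of Lemma 3. There are finitely many initial states. So by (C), the same bound holds on an open set of rates.

**Case (a).** Fix $i$, and write $T'=TL^2$. Suppose $C_j$ is $i$-good at time $mT'$. Fill all vacancies with the other type, freeze the outside of $jLe_1+B(KL)$ at that type, and run the frozen process with the given marks for time $T'$. Call $(j,m)$ open if $C_{j-1}$ and $C_{j+1}$ are then $i$-good. If $C_j$ is not $i$-good at time $mT'$, call $(j,m)$ open by convention.

Given the past, these events at level $m$ are $(2K+1)$-dependent. Applying (D) level by level, the open sites dominate an i.i.d. field independent of the initial state. Let the seeds be the initially $i$-good cubes. By (M), if $(j,m)$ is wet, then $C_j$ is $i$-good in the true process at time $mT'$. Lemma 3(a), with one spatial dimension, gives
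$$\liminf_{m\to\infty}\mathbb P(C_0\text{ is $i$-good at time }mT')\ge3/4\qquad(i=1,2).$$

So $C_0$ contains both types at time $mT'$ with probability at least $1/2-o(1)$. Two given individuals both survive a further time $T'$ with probability $e^{-(\delta_1+\delta_2)T'}$. Hence
$$\liminf_{t\to\infty}\mathbb P(C_0\text{ contains both types at time }t)>0 .$$
By translation invariance, both densities stay bounded away from zero.

Let $\nu$ be a limit point of the time averages of the law of $\xi_t$. It is stationary and translation invariant. It gives positive probability to the event $E$ that both types are present. The process cannot enter $E$ from $E^c$, so by stationarity it almost surely does not leave $E$ either. Thus $\nu(\cdot\mid E)$ is stationary and translation invariant. Under a translation-invariant law, a type that is present almost surely occupies infinitely many sites. This proves (a).

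**Case (b).** Put $D=kd\ge d_0$. Take $K$, $L$, $T$ and the open set of rates obtained above for nearest neighbours on $\mathbb Z^D$. Let $\iota:\mathbb Z^D\to\mathbb Z^d$ be a homomorphism that maps the basis vectors bijectively to the vectors $M^je_i$, with $\iota(e_1)=M^{k-1}e_1$. It maps the neighbours of $x$ bijectively onto those of $\iota(x)$. If $M>2KL+2$, uniqueness of base-$M$ expansions shows that $\iota$ is injective on the tube $\mathbb Z\times\{-KL-1,\dots,KL+1\}^{D-1}$. This tube contains all the boxes used in case (a), together with their neighbours. The frozen processes in the images of these boxes are therefore exact copies of those on $\mathbb Z^D$, with the same range of dependence. The argument for (a) applies with $\iota(C_j)$ in place of $C_j$. ∎
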